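\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage[hidelinks]{hyperref}

\declaretheorem[name=Theorem]{theorem}
\declaretheorem[name=Lemma,sibling=theorem]{lemma}
\declaretheorem[name=Corollary,sibling=theorem]{corollary}
\declaretheorem[name=Proposition,sibling=theorem]{proposition}
\declaretheorem[name=Definition,sibling=theorem,style=definition]{definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\osc}{osc}

\title{Non-Additive Discrepancy:\\ A Beck-Fiala Theorem for Any Number of Colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

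\begin{document}
\maketitle

\begin{abstract}
Avila, Rohwedder and Wennmann [ESA'26] proved that coverage functions on $n$ items, each of which covers at most $t$ elements, have $k$-color discrepancy $\OO(\sqrt{t^3k}\log(nkt))$. They also observed that discrepancy $t$ can be unavoidable.

We show that the discrepancy is at most $2t$ for all $n$ and $k$, and at most $t$ for two colors. The first bound is optimal up to a factor of two and the second is exact. Both hold for arbitrary set functions, provided that the absolute marginal values of each item sum to at most $t$. This answers a question of Hollender, Manurangsi, Meka and Suksompong [ITCS'26] that was open even for $t=2$. The proofs are topological and do not give efficient algorithms. For coverage functions, we also give polynomial-time algorithms with discrepancy $\OO(t^{3/2}\log(nt))$, independent of $k$, and $4k^3t^3$, independent of $n$.
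\end{abstract}

\section{Introduction}

Discrepancy theory asks how evenly indivisible items can be split when many criteria must be balanced at once. Classically, the items are the vertices of a hypergraph, and every hyperedge should receive about as many red vertices as blue ones. Spencer~\cite{Spencer} showed that an imbalance of $\OO(\sqrt n)$ is achievable for $n$ hyperedges on $n$ vertices. Beck and Fiala~\cite{BF} showed that an imbalance below $2t$ is achievable when every vertex has degree at most $t$, however large the hypergraph is. Bukh~\cite{Bukh} lowered this to $2t-\log^* t$ for large $t$. Recently, Guo, Fang and Lu~\cite{GFL} proved the Koml\'os conjecture and with it the bound $3\sqrt{2\pi t}$. An elementary proof~\cite{KL} and an efficient algorithm~\cite{GFLalg}, both with larger constants, followed shortly afterwards.

All of these results concern additive criteria. Motivated by fair division, Hollender, Manurangsi, Meka and Suksompong~\cite{HMMS} and Dupr\'e la Tour and Fujii~\cite{DF} extended the problem to general set functions.

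\begin{definition}
Let $\F=\{f_1,\dots,f_m:2^{[n]}\to\R\}$. The discrepancy of a $k$-coloring $\chi:[n]\to[k]$ is
\[
\disc(\F,\chi):=\max_{i\in[m]}\ \max_{\ell,\ell'\in[k]}\big|f_i(\chi^{-1}(\ell))-f_i(\chi^{-1}(\ell'))\big|,
\]
and $\disc(\F,k)$ is its minimum over all $k$-colorings.
\end{definition}

For $m$ functions that are $1$-Lipschitz, the discrepancy is $\OO(\sqrt{m\log(mk)})$ if $k$ is a prime power~\cite{DF}; see~\cite{HMMS} for a similar bound for primes. The proofs rest on necklace splitting theorems, whose known extension to other values of $k$ uses additivity. Hollender et al.\ also asked for an analogue of the Beck-Fiala theorem~\cite[Question~2]{HMMS}: if each item influences at most $t$ of the functions, is the two-color discrepancy bounded in terms of $t$ alone? They obtained $\OO((nt\log(nt))^{1/3})$ and noted that the question is open even for $t=2$. Avila, Rohwedder and Wennmann then obtained a much smaller bound for sparse coverage functions, which we define below.

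\begin{theorem}[\cite{ARW}]\label{thm:ARW}
For every $t$-sparse family of coverage functions and every $k$, a polynomial-time algorithm finds, with high probability, a $k$-coloring of discrepancy $\OO(\sqrt{t^3k}\log(nkt))$.
\end{theorem}

To our knowledge, this is the best earlier bound for such families. The lower bound given in~\cite{ARW} is $t$, which raises three questions:
\begin{itemize}
\item Must the discrepancy depend on $n$ or on $k$?
\item Is it linear in $t$?
\item Is the coverage structure needed?
\end{itemize}

\subsection{Sparse Families of Functions}

A coverage function can be described by listing, for each element of its universe, the set of items that cover this element.

\begin{definition}[$t$-Sparse Family of Coverage Functions~\cite{ARW}]
Let $\Ss_1,\dots,\Ss_m$ be multisets of subsets of $[n]$ such that every item lies in at most $t$ of all these sets, counted with multiplicity. The functions $f_i(T)=|\{S\in\Ss_i: S\cap T\neq\emptyset\}|$ form a \emph{$t$-sparse family of coverage functions}.
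\end{definition}

Our main results use only one property of these families.

\begin{definition}[$t$-Bounded Family]
A family $\F=\{f_1,\dots,f_m:2^{[n]}\to\R\}$ is \emph{$t$-bounded} if
\[
\sum_{i\in[m]}\big|f_i(T\cup\{j\})-f_i(T)\big|\le t\qquad\text{for all } T\subseteq[n] \text{ and } j\in[n].
\]
\end{definition}

The functions need not be monotone or submodular. The following families are $t$-bounded:
\begin{itemize}
\item Every $t$-sparse family of coverage functions, since adding an item covers at most $t$ new elements in total.
\item Every family of $1$-Lipschitz functions in which each item influences at most $t$ functions. This is the setting of~\cite[Question~2]{HMMS}, and it contains the classical Beck-Fiala setting.
\item Every family of $t$ functions that are $1$-Lipschitz.
\end{itemize}

\subsection{Our Contribution}

\paragraph*{Main Result.}
The following theorem settles all three questions.

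\begin{restatable}{theorem}{AllColors}\label{thm:main}
For every $k\ge2$, every $t$-bounded family $\F$ satisfies $\disc(\F,k)\le 2t$.
\end{restatable}

For two colors, we obtain the exact constant.

\begin{restatable}{theorem}{TwoColors}\label{thm:two}
Every $t$-bounded family $\F$ satisfies $\disc(\F,2)\le t$.
\end{restatable}

A single item that covers $t$ elements of one function forces discrepancy $t$ for every $k\ge2$~\cite{ARW}. Together with the examples above, this gives the following consequences.

\begin{corollary}
Let $k\ge2$.
\begin{enumerate}
\item The largest $k$-color discrepancy of a $t$-sparse family of coverage functions lies between $t$ and $2t$. For $k=2$, it equals $t$.
\item If all functions are $1$-Lipschitz and each item influences at most $t$ of them, then the $k$-color discrepancy is at most $2t$, and at most $t$ for $k=2$.
\item Any $m$ functions that are $1$-Lipschitz have $k$-color discrepancy at most $2m$.
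\end{enumerate}
\end{corollary}

The second statement answers the question of Hollender et al. The third is of interest when $k$ is not a prime power. In that case a single function is covered by the equipartition theorem of Avvakumov and Karasev~\cite{AK}, but for several functions we know of no earlier bound independent of $n$. For hypergraphs, Theorem~\ref{thm:two} halves the bound of Beck and Fiala, although it is weaker than~\cite{GFL} for large $t$.

Unlike Theorem~\ref{thm:ARW}, our two theorems are existence statements. We therefore also improve what can be achieved efficiently.

\begin{restatable}{theorem}{Algorithms}\label{thm:alg}
Given a $t$-sparse family of coverage functions and $k\ge 2$, we can compute in polynomial time
\begin{enumerate}
\item[(a)] a $k$-coloring that has discrepancy $\OO(t^{3/2}\log(nt))$ with probability at least $1-(nt)^{-3}$, and
\item[(b)] deterministically, a $k$-coloring of discrepancy at most $4k^3t^3$.
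\end{enumerate}
\end{restatable}

Part (a) removes the factor $\sqrt k$ from Theorem~\ref{thm:ARW}. Part (b) gives constant discrepancy for constant $t$ and $k$.

\paragraph*{Technical Overview.}
The topological proofs in~\cite{HMMS,DF} find one fractional coloring and then round it. We instead search for an entire \emph{path} of integral colorings, along which the items change color many times.

Take two colors, and suppose that every coloring has discrepancy above some $C>t$. The classical parametrization of necklace splittings~\cite{HR,AW} provides an $N$-dimensional sphere of paths with at most $N$ color changes each. Along a path, we record for each function whether red leads by more than $C$, blue leads by more than $C$, or neither. Reversing a lead takes a total change of more than $2C$, while one color change contributes at most $2t$ over all functions. For large $N$, the record therefore has fewer than $N$ sign changes. The Borsuk-Ulam theorem gives a path whose record has $N$ vanishing moments, and this is impossible for a nonzero function with so few sign changes. The numbers $n$ and $m$ enter only the choice of $N$. We give the details in Section~\ref{sec:two}.

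For general $k$, the symmetries of the colors alone do not supply a suitable Borsuk-Ulam theorem. In Section~\ref{sec:all}, we use paths that end at a cyclic relabeling of their starting point. Repeating such a path $k$ times closes a loop, and shifting time defines an action of the \emph{circle}. For this action a Borsuk-Ulam theorem holds whatever $k$ is, and Fourier coefficients take the place of moments. The comparison between the length of loops and the dimension of a family of loops is in the spirit of Gromov's work on dilatation~\cite{Gromov}.

The algorithms in Section~\ref{sec:alg} build on the method of~\cite{ARW}, which rounds one set of non-interacting items at a time. We combine it with recursive halving of the colors, as in~\cite{DS}, and with a version of the pairing strategy of Hales and Jewett~\cite{HJ}.

\subsection{Future Directions}

We do not know how to find a coloring of discrepancy $\OO(t)$ in polynomial time, even for coverage functions. The algorithms behind Theorem~\ref{thm:ARW} and Theorem~\ref{thm:alg}(a) keep every color class close to its expected value under a uniformly random coloring. The next proposition, proved in Appendix~\ref{sec:appendix}, shows that this strategy cannot improve the exponent $3/2$.

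\begin{restatable}{proposition}{Barrier}\label{prop:barrier}
For every $d\ge2$, there is a $(2d-1)$-sparse family of coverage functions with the following property. Every $2$-coloring has a color class $T$ such that $|f(T)-\E f(X)|\ge d^{3/2}/8$ for some function $f$ of the family, where $X$ is a uniformly random set of items.
\end{restatable}

Two questions about existence also remain. For $k\ge3$, we have not determined the best constant in Theorem~\ref{thm:main}, which lies between $1$ and $2$. For $1$-Lipschitz functions with $t$ influenced functions per item, the true bound could be $\OO(\sqrt t)$, as in the additive case.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$, and $\{y\}=y-\lfloor y\rfloor$ for a real number $y$. Let $\T=\R/k\Z$ be the circle of length $k$, and let $\omega(\tau)=e^{2\pi\mathrm{i}\tau/k}$. The Fourier coefficients of a real function $\phi\in L^2(\T)$ are
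\[
\hat\phi(r)=\int_\T\phi(\tau)\,\omega(r\tau)\,d\tau .
\]
Translating $\phi$ by $\alpha$, that is, replacing it by $\phi(\cdot-\alpha)$, multiplies $\hat\phi(r)$ by $\omega(\alpha)^r$.

\subsection{Sign Changes of Step Functions}

A \emph{step function} on a half-open interval or on $\T$ is constant on each of finitely many pieces $[a,b)$ with $a<b$. For a real step function $h$, let $\TV(h)$ be the sum of the absolute values of its jumps, and let $\osc(h)=\max h-\min h$. To count the \emph{sign changes} of $h$, list its values in order, delete the zeros, and count the neighboring pairs of opposite sign. On $\T$ the list is cyclic, so this number is even.

The next lemma is classical; its second part is the Sturm-Hurwitz theorem.

\begin{restatable}{lemma}{SignChanges}\label{lem:sign}
Let $\phi$ be a real step function that is not identically zero.
\begin{enumerate}
\item[(i)] If $\phi$ is defined on an interval and has at most $N-1$ sign changes, then $\int u^r\phi(u)\,du\ne0$ for some $r\in\{0,\dots,N-1\}$.
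\item[(ii)] If $\phi$ is defined on $\T$, has $2a$ sign changes and satisfies $\hat\phi(0)=0$, then $\hat\phi(r)\neq0$ for some $r\in[a]$.
\end{enumerate}
\end{restatable}

A proof is included in Appendix~\ref{sec:appendix}.

\subsection{Borsuk-Ulam Theorems}

Both of the following results can be found in~\cite{Matousek}.

\begin{lemma}[Borsuk-Ulam Theorem]\label{lem:BU}
Every continuous map $\Psi:S^N\to\R^N$ with $\Psi(-w)=-\Psi(w)$ has a zero.
\end{lemma}

\begin{lemma}[Dold's Theorem~\cite{Dold}]\label{lem:Dold}
Let $p$ be a prime, and let $\Z_p$ act freely and linearly on the spheres $S^a$ and $S^b$. If there is a continuous equivariant map $S^a\to S^b$, then $a\le b$.
\end{lemma}

We apply Dold's theorem to $\Sigma_q=\{w\in\C^q:\max_s|w_s|=1\}$. Radial projection identifies this set with $S^{2q-1}$ and commutes with multiplication by unit complex numbers.

\begin{lemma}\label{lem:circle}
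Let $q\ge2$, and let $\Psi:\Sigma_q\to\C^{q-1}$ be continuous. If $\Psi_r(\zeta w)=\zeta^r\Psi_r(w)$ for all $r\in[q-1]$, $w\in\Sigma_q$ and $|\zeta|=1$, then $\Psi$ has a zero.
\end{lemma}

\begin{proof}
Choose a prime $p\ge q$. The $p$-th roots of unity act freely on $\Sigma_q$ by multiplication. They also act on $S^{2q-3}\subseteq\C^{q-1}$ by $(z_r)_r\mapsto(\zeta^rz_r)_r$, and this action is free because $p$ divides no $r\in[q-1]$. If $\Psi$ had no zero, then $\Psi/\|\Psi\|_2$ would contradict Lemma~\ref{lem:Dold}.
\end{proof}

\section{Bounded Families with Two Colors}\label{sec:two}

We begin with two colors, where the argument is simplest.

\TwoColors*

Identify $2$-colorings with vectors $x\in\{-1,1\}^n$. A \emph{path} is a step function $x:[0,1)\to\{-1,1\}^n$, and its \emph{length} is the total number of jumps of its $n$ coordinates. We index paths by $\Omega_N=\{w\in\R^{N+1}:\|w\|_1=n\}$, which radial projection identifies with $S^N$.

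\begin{lemma}\label{lem:paths}
For every $N\ge 1$, there are paths $x^w$, $w\in\Omega_N$, such that
\begin{enumerate}
\item[(i)] $x^w$ has length at most $N$,
\item[(ii)] $x^{-w}=-x^w$, and
\item[(iii)] the measure of $\{\tau:x^{w'}(\tau)\ne x^w(\tau)\}$ tends to $0$ as $w'\to w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut $[0,n)$ into consecutive half-open intervals of lengths $|w_1|,\dots,|w_{N+1}|$. Let $\sigma^w$ equal the sign of $w_s$ on the $s$-th interval, and set $x^w_j(\tau)=\sigma^w(j-1+\tau)$. The function $\sigma^w$ has at most $N$ jumps and $\sigma^{-w}=-\sigma^w$, which gives (i) and (ii). The cut points depend continuously on $w$, and an interval changes its sign only when its length passes through zero. This gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Suppose that $\disc(\F,2)>t$, and fix $C$ with $t<C<\disc(\F,2)$. Choose $N$ so large that $tN/C+m\le N$. For a coloring $x$, let
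\[
g_i(x)=f_i(\{j:x_j=1\})-f_i(\{j:x_j=-1\}).
\]
Then $g_i(-x)=-g_i(x)$. Recoloring one item adds it to one class and removes it from the other, so it moves the vector $(g_1,\dots,g_m)$ by at most $2t$ in the $\ell_1$-norm. Applying this to one jump at a time, we obtain for the paths of Lemma~\ref{lem:paths}
\begin{equation}\label{eq:tv-two}
\sum_{i\in[m]}\TV(g_i\circ x^w)\le 2tN .
\end{equation}
Define a step function $\phi^w$ on $[0,m)$ by setting, for $i\in[m]$ and $\tau\in[0,1)$,
\[
\phi^w(i-1+\tau)=
\begin{cases}
1&\text{if } g_i(x^w(\tau))>C,\\
-1&\text{if } g_i(x^w(\tau))<-C,\\
0&\text{otherwise.}
\end{cases}
\]
Since every coloring has discrepancy above $C$, the function $\phi^w$ is not identically zero. Each sign change within the block $[i-1,i)$ uses more than $2C$ of the variation of $g_i\circ x^w$. At most $m-1$ further sign changes involve two different blocks. By~\eqref{eq:tv-two}, $\phi^w$ has at most $tN/C+m-1\le N-1$ sign changes. Lemma~\ref{lem:sign}(i) now shows that
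\[
\Psi(w)=\Big(\int_0^m u^r\phi^w(u)\,du\Big)_{r=0}^{N-1}\in\R^N
\]
is nonzero for all $w\in\Omega_N$. But $\Psi$ is odd by Lemma~\ref{lem:paths}(ii) and continuous by Lemma~\ref{lem:paths}(iii). This contradicts Lemma~\ref{lem:BU}.
\end{proof}

\section{Bounded Families with Any Number of Colors}\label{sec:all}

We now turn to the main theorem.

\AllColors*

The proof has two steps. First, we construct a $(2q-1)$-dimensional sphere of short loops of colorings. Second, we assign to every loop $q-1$ complex numbers, which cannot all vanish if the loop is short and contains a coloring of large discrepancy. In this section, the colors are the elements of $\Z_k$.

\subsection{Constructing a Sphere of Short Loops}

\begin{definition}[Loop]
A \emph{loop} is a step function $\tau\mapsto\chi_\tau$ from $\T$ to the colorings $[n]\to\Z_k$ such that
\[
\chi_{\tau+1}(j)=\chi_\tau(j)+1\qquad\text{for all }\tau\in\T\text{ and }j\in[n].
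\]
Its \emph{length} is the number of pairs $(j,\tau)\in[n]\times[0,1)$ such that the color of $j$ jumps at time $\tau$. Its \emph{traces} are the step functions $h_i(\tau)=f_i(\chi_\tau^{-1}(0))$ on $\T$, for $i\in[m]$.
\end{definition}

Although the traces follow only the color $0$, they control all colors.

\begin{lemma}\label{lem:traces}
Let $\F$ be $t$-bounded. The traces of a loop of length at most $N$ satisfy
\[
\disc(\F,\chi_0)\le\max_{i\in[m]}\osc(h_i)
\qquad\text{and}\qquad
\sum_{i\in[m]}\TV(h_i)\le 2tN .
\]
\end{lemma}

\begin{proof}
Since $\chi_{-\ell}=\chi_0-\ell$, we have $f_i(\chi_0^{-1}(\ell))=h_i(-\ell)$ for every color $\ell$. This proves the first inequality.

Suppose that item $j$ jumps from color $a$ to color $b\neq a$ at time $\tau\in[0,1)$. It then jumps from $a+r$ to $b+r$ at time $\tau+r$, for $r=0,\dots,k-1$. Exactly one of these $k$ jumps leaves color $0$, and exactly one enters it. Over the whole circle, the class of color $0$ thus undergoes at most $2N$ insertions and deletions of single items. Each of them moves $(h_1,\dots,h_m)$ by at most $t$ in the $\ell_1$-norm.
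\end{proof}

The next lemma is the counterpart of Lemma~\ref{lem:paths}. Again, one additional dimension costs one additional jump.

\begin{lemma}\label{lem:loops}
For every $q\ge1$, there are loops $\chi^w$, $w\in\Sigma_q$, such that
\begin{enumerate}
\item[(i)] $\chi^w$ has length at most $n+2q$,
\item[(ii)] $\chi^{\omega(\alpha)w}_\tau=\chi^w_{\tau-\alpha}$ for all $\alpha,\tau\in\T$, and
\item[(iii)] the measure of $\{\tau\in\T:\chi^{w'}_\tau\ne\chi^w_\tau\}$ tends to $0$ as $w'\to w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $w_s=|w_s|\,\omega(\theta_s)$ with $\theta_s\in\T$. Call an index $s\in[q]$ \emph{active} for item $j$ at time $\tau$ if
\[
j-1+\{\tau-\theta_s\}<n|w_s| .
\]
An index with $w_s=0$ is never active, so the choice of its $\theta_s$ is irrelevant. An index with $|w_s|=1$ is always active, and such an index exists. We may therefore define
\[
\chi^w_\tau(j)=\lfloor\tau-\theta_s\rfloor \bmod k,\qquad\text{where $s$ is the largest index active for $j$ at time $\tau$.}
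\]
Increasing $\tau$ by $1$ leaves the active indices unchanged and increases each floor by $1$. Multiplying $w$ by $\omega(\alpha)$ adds $\alpha$ to each $\theta_s$. Hence $\chi^w$ is a loop and (ii) holds.

For (i), fix an item $j$. An index $s$ is always active for $j$ if $n|w_s|\ge j$, and never active for $j$ if $n|w_s|\le j-1$. Otherwise we call $s$ \emph{partial} for $j$. A partial index is active exactly on the integer translates of the interval $[\theta_s,\theta_s+n|w_s|-j+1)$, and $\lfloor\tau-\theta_s\rfloor$ is constant on each translate. Let $s_0$ be the largest index that is always active for $j$. At any time, the largest active index is $s_0$ or a partial one. So the color of $j$ can jump only at times $\tau\equiv\theta_{s_0}\pmod 1$ and at the endpoints of the intervals of its partial indices. In $[0,1)$, this allows one jump, plus two for each partial index. Every index is partial for at most one item, so the length is at most $n+2q$.

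For (iii), let $w'\to w$. If $w_s=0$, then the set of times at which $s$ is active for some item under $w'$ has measure at most $kn|w'_s|$, which tends to $0$. If $w_s\ne0$, then $|w'_s|\to|w_s|$ and $\theta'_s\to\theta_s$. In this case, the activity of $s$ and the value $\lfloor\tau-\theta_s\rfloor\bmod k$ agree under $w$ and $w'$ outside a set of times whose measure tends to $0$. Outside the union of these $q$ exceptional sets, the two loops coincide.
\end{proof}

\subsection{Detecting a Large Oscillation}

We first turn each trace into a function of mean zero that vanishes precisely when the trace has small oscillation.

\begin{lemma}\label{lem:shrink}
For every $C>0$, there is a continuous map $\Phi:L^2(\T)\to L^2(\T)$ that commutes with translations and has the following property. If $h$ is a step function, then $\phi=\Phi(h)$ is a step function such that
\begin{enumerate}
\item[(i)] $\hat\phi(0)=0$,
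\item[(ii)] $\phi=0$ if and only if $\osc(h)\le C$, and
\item[(iii)] $\phi$ has at most $\TV(h)/C$ sign changes.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be the set of all $u\in L^2(\T)$ with $|u(\tau)-u(\tau')|\le C$ for almost all pairs $(\tau,\tau')$. This set is nonempty, closed, convex and invariant under translations. The nearest-point projection $\Pi$ onto $K$ is therefore continuous and commutes with translations. Set $\Phi(h)=h-\Pi(h)$.

Property (ii) is immediate. Adding a constant to $\Pi(h)$ keeps it in $K$ and so cannot bring it closer to $h$. Hence $h-\Pi(h)$ is orthogonal to the constants, which is (i).

For (iii), choose $c$ such that $\Pi(h)$ takes values in $[c,c+C]$ almost everywhere. Clipping $h$ to $[c,c+C]$ gives a function in $K$ that is almost everywhere at least as close to $h$ as $\Pi(h)$ is. By uniqueness of the nearest point, this function equals $\Pi(h)$. Thus $\phi$ is a step function that is positive exactly where $h>c+C$ and negative exactly where $h<c$. Each of its sign changes uses more than $C$ of the variation of $h$.
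\end{proof}

We will only know the \emph{total} number of sign changes of the $m$ resulting functions. Applying Lemma~\ref{lem:sign}(ii) to each function separately would therefore lose a factor of $m$. We avoid this loss by multiplying generating polynomials, so that their orders of vanishing add.

\begin{lemma}\label{lem:merge}
For every $q\ge2$, there is a continuous map $\Gamma:L^2(\T)^m\to\C^{q-1}$ such that
\begin{enumerate}
\item[(i)] translating all of $\phi_1,\dots,\phi_m$ by $\alpha$ multiplies $\Gamma_r(\phi_1,\dots,\phi_m)$ by $\omega(\alpha)^r$, and
\item[(ii)] $\Gamma(\phi_1,\dots,\phi_m)\ne0$ whenever the $\phi_i$ are step functions of mean zero that are not all zero and have at most $2(q-1)$ sign changes in total.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i\in[m]$, define
\[
\varepsilon_i=\max_{i'\in[m]}\|\phi_{i'}\|_2-\|\phi_i\|_2,
\qquad
P_i(z)=\varepsilon_i+\sum_{r=1}^{q-1}\hat\phi_i(r)\,z^r .
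\]
For $r\in[q-1]$, let $\Gamma_r$ be the coefficient of $z^r$ in $P(z)=\prod_{i\in[m]}P_i(z)$. This is a continuous function of $\phi_1,\dots,\phi_m$. A translation by $\alpha$ fixes every $\varepsilon_i$ and replaces $P(z)$ by $P(\omega(\alpha)z)$, which proves (i).

For (ii), let $2a_i$ be the number of sign changes of $\phi_i$, so that $\sum_i a_i\le q-1$. The set $I=\{i:\varepsilon_i=0\}$ is nonempty. For $i\in I$, the function $\phi_i$ has the largest norm and is therefore nonzero. By Lemma~\ref{lem:sign}(ii), $P_i$ then vanishes at $z=0$ to an order between $1$ and $a_i$. For $i\notin I$, we have $P_i(0)\neq0$. Hence $P$ vanishes at $z=0$ to an order $r$ with $1\le r\le\sum_{i\in I}a_i\le q-1$, and $\Gamma_r\ne0$ for this $r$.
\end{proof}

It remains to compose these maps.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\disc(\F,k)>2t$, and fix $C$ with $2t<C<\disc(\F,k)$. Since $2t/C<1$, we can choose $q\ge2$ with
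\begin{equation}\label{eq:q}
t(n+2q)/C\le q-1 .
\end{equation}
For $w\in\Sigma_q$, let $h^w_1,\dots,h^w_m$ be the traces of the loop $\chi^w$ from Lemma~\ref{lem:loops}. With the maps from Lemmas~\ref{lem:shrink} and~\ref{lem:merge}, set
\[
\phi_i^w=\Phi(h^w_i)\qquad\text{and}\qquad \Psi(w)=\Gamma(\phi^w_1,\dots,\phi^w_m)\in\C^{q-1}.
\]
Each $f_i$ is bounded, so $w\mapsto h^w_i$ is continuous into $L^2(\T)$ by Lemma~\ref{lem:loops}(iii). Hence $\Psi$ is continuous. By Lemma~\ref{lem:loops}(ii), multiplying $w$ by $\omega(\alpha)$ translates every $h^w_i$, and thus every $\phi^w_i$, by $\alpha$. Lemma~\ref{lem:merge}(i) then gives $\Psi_r(\zeta w)=\zeta^r\Psi_r(w)$ for all $|\zeta|=1$. By Lemma~\ref{lem:circle}, there is a point $w$ with $\Psi(w)=0$.

The coloring $\chi^w_0$ has discrepancy above $C$. By Lemma~\ref{lem:traces}, some trace $h_i^w$ has oscillation above $C$, so the functions $\phi^w_i$ are not all zero. They have mean zero. By Lemmas~\ref{lem:shrink}(iii), \ref{lem:traces} and~\ref{lem:loops}(i), their total number of sign changes is at most
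\[
\frac1C\sum_{i\in[m]}\TV(h^w_i)\le\frac{2t(n+2q)}{C}\le 2(q-1),
\]
where the last step is~\eqref{eq:q}. Lemma~\ref{lem:merge}(ii) gives $\Psi(w)\ne0$, a contradiction.
\end{proof}

\section{Sparse Coverage Functions in Polynomial Time}\label{sec:alg}

This section contains the two algorithms.

\Algorithms*

We assume $n\ge 2$. If $k\ge n$, then giving each item its own color yields discrepancy at most $t$. So we may assume $2\le k<n$, and in particular $nt\ge3$. After deleting empty sets and functions without sets, there are at most $nt$ sets and at most $nt$ functions.

\subsection{Rounding Sums of Products}

Both algorithms use one rounding procedure. It is the procedure of~\cite{ARW} in a more general form, and its inner step is the multicolor Beck-Fiala argument (see~\cite{Biedl}).

Consider finitely many \emph{variables} $v$, each with a finite set of \emph{options} $a$. A fractional assignment $y$ gives each variable a probability vector $(y_{v,a})_a$. A \emph{term} $\pi$ is a product
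\[
\pi(y)=\prod_{v\in V_\pi}\Big(1-\sum_a\beta_{\pi,v,a}\,y_{v,a}\Big)
\]
over a set $V_\pi$ of variables, with rational $\beta_{\pi,v,a}\in[0,1]$. We set $\beta_{\pi,v,a}=0$ for $v\notin V_\pi$. The given terms are partitioned into \emph{rows}, and $G_r$ denotes the sum of the terms in row $r$.

\begin{restatable}{lemma}{Rounding}\label{lem:round}
Suppose that $\sum_\pi\beta_{\pi,v,a}\le\lambda$ for all $v$ and $a$, and that every variable shares a term with fewer than $R$ other variables, where $\lambda>0$ and $R$ is an integer. Given a rational fractional assignment $y$, we can compute in polynomial time an integral assignment $y'$ with either of the following guarantees.
\begin{enumerate}
\item[(i)] Deterministically, $|G_r(y')-G_r(y)|\le2\lambda R$ for every row $r$.
\item[(ii)] For every row $r$ and every $u>0$, we have $\Pr\big(|G_r(y')-G_r(y)|>2\lambda\sqrt{2Ru}\big)\le2e^{-u}$.
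\end{enumerate}
\end{restatable}

The proof is in Appendix~\ref{sec:appendix}.

\subsection{Removing the Dependence on the Number of Colors}

For $A\subseteq[n]$ and $\kappa\ge1$, let
\[
M_i(A,\kappa)=\sum_{S\in\Ss_i}(1-1/\kappa)^{|S\cap A|},\qquad\text{where }0^0=1 .
\]
This is the expected number of sets in $\Ss_i$ that a fixed color misses when $A$ is colored uniformly with $\kappa$ colors. In particular, $M_i(A,1)=|\Ss_i|-f_i(A)$. We split the colors in halves, and show that the error of a split is small when many colors are involved. Let $L=\ln(nt)\ge1$.

\begin{lemma}\label{lem:split}
Let $A\subseteq[n]$ and $2\le\kappa\le n$, and set $\kappa_1=\lfloor\kappa/2\rfloor$ and $\kappa_2=\lceil\kappa/2\rceil$. In polynomial time, we can compute a partition $A=A_1\cup A_2$ such that, with probability at least $1-(nt)^{-4}$,
\[
|M_i(A_a,\kappa_a)-M_i(A,\kappa)|\le 80\,t^{3/2}L/\sqrt\kappa\qquad\text{for all }i\in[m]\text{ and }a\in\{1,2\}.
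\]
\end{lemma}

\begin{proof}
Let $s=\lceil2\kappa L\rceil\le3\kappa L$. Call a set $S$ \emph{small} if $|S\cap A|\le s$, and let $S'=S\cap A$ in this case. Otherwise, call $S$ \emph{big} and let $S'$ be any $s$ items of $S\cap A$.

The variables are the items $j\in A$, with options $a\in\{1,2\}$ and initial values $y_{j,a}=\kappa_a/\kappa$. For every set $S$ and every $a$, we use the term $\prod_{j\in S'}(1-y_{j,a}/\kappa_a)$. For each pair $(i,a)$, the small sets of $\Ss_i$ form one row and the big sets form another. There are at most $4nt$ rows.

Since $\kappa_a\ge\kappa/3$, Lemma~\ref{lem:round}(ii) applies with $\lambda=3t/\kappa$ and $R=ts$. Let $A_a$ be the set of items that receive option $a$, and take $u=7L$. With probability at least $1-8nt\,e^{-7L}\ge1-(nt)^{-4}$, every row changes by at most
\[
\Delta:=2\lambda\sqrt{2Ru}\le\frac{6t}{\kappa}\sqrt{42\,t\kappa}\;L\le 39\,t^{3/2}L/\sqrt\kappa .
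\]
The term of $(S,a)$ starts at $(1-1/\kappa)^{|S'|}$ and ends at $(1-1/\kappa_a)^{|S'\cap A_a|}$. The contributions of the small sets to $M_i(A,\kappa)$ and to $M_i(A_a,\kappa_a)$ therefore differ by at most $\Delta$.

A row of big sets starts at a value of at most $nt\,e^{-s/\kappa}\le1/(nt)$. Replacing $S'$ by $S\cap A$ can only decrease a term. So the contributions of the big sets to both quantities lie in $[0,\Delta+1/(nt)]$. The total difference is at most $2\Delta+1/(nt)$, and $1/(nt)\le1/\sqrt\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}(a)]
Start with $([n],k)$, and apply Lemma~\ref{lem:split} recursively until every part has one color. This takes $k-1<n$ splits, and all of them succeed with probability at least $1-(nt)^{-3}$. Since $\lceil\kappa/2\rceil\le2\kappa/3$ for $\kappa\ge2$, the values of $\kappa$ along a branch decrease geometrically. Every final part $A$ thus satisfies
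\[
|M_i(A,1)-M_i([n],k)|\le80\,t^{3/2}L\cdot\frac1{\sqrt2}\sum_{r\ge0}(2/3)^{r/2}\le320\,t^{3/2}L .
\]
As $M_i(A,1)=|\Ss_i|-f_i(A)$, the discrepancy is at most $640\,t^{3/2}\ln(nt)$.
\end{proof}

\subsection{Removing the Dependence on the Number of Items}

We tie items together so that every large set is certain to contain all colors, while the colors remain symmetric.

\begin{proof}[Proof of Theorem~\ref{thm:alg}(b)]
In this proof, a set is \emph{big} if it has at least $kt$ items, and \emph{small} otherwise. Every item lies in at most $t$ sets, so any $r$ big sets together contain at least $rk$ items. By Hall's theorem, a bipartite matching algorithm finds $k$ items in each big set such that no item is chosen twice. We call each of these $k$-tuples a \emph{group}, and make every remaining item a group of its own.

The groups are the variables, and their options are the elements of $\Z_k$. Option $a$ gives the items of a group the colors $a,a+1,\dots$ in a fixed order. Every big set then contains all $k$ colors and contributes equally to all color classes.

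For every small set $S$ and every color $\ell$, define a term $\pi$ over the groups that meet $S$. Let $\beta_{\pi,v,a}=1$ if option $a$ gives color $\ell$ to an item of $v\cap S$, and let $\beta_{\pi,v,a}=0$ otherwise. For an integral assignment, this term indicates that $S$ misses color $\ell$. Row $(i,\ell)$ consists of the terms of color $\ell$ for the small sets in $\Ss_i$. Under the uniform assignment $y_{v,a}=1/k$, the term equals $\prod_v(1-|v\cap S|/k)$. Hence the initial value of row $(i,\ell)$ does not depend on $\ell$.

A group has at most $k$ items, each in at most $t$ sets, and a small set meets fewer than $kt$ groups. So Lemma~\ref{lem:round}(i) applies with $\lambda=kt$ and $R=k^2t^2$. Every row changes by at most $2k^3t^3$, and the discrepancy is at most $4k^3t^3$.
\end{proof}

\appendix
\section{Appendix}\label{sec:appendix}

Here we supply the three deferred proofs.

\SignChanges*

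\begin{proof}
Each sign change involves two pieces of $\phi$. Mark the left endpoint of the later one, and call the marked points $\tau_1,\tau_2,\dots$. They are distinct. Let
\[
p(u)=\prod_\nu(u-\tau_\nu)\quad\text{in case (i)},\qquad
p(\tau)=\prod_{\nu=1}^{2a}\sin\frac{\pi(\tau-\tau_\nu)}{k}\quad\text{in case (ii)}.
\]
In both cases, $p$ vanishes only at the marked points and changes sign at each of them. After possibly replacing $p$ by $-p$, we have $p\phi\ge0$ everywhere, and hence $\int p\phi>0$.

In case (i), $p$ is a polynomial of degree at most $N-1$, which proves the claim. In case (ii), $p$ is a linear combination of the functions $\omega(r\tau)$ with integers $|r|\le a$, so $\hat\phi(r)\ne0$ for one such $r$. The claim follows because $\hat\phi(0)=0$ and $\hat\phi(-r)=\overline{\hat\phi(r)}$.
\end{proof}

\Rounding*

\begin{proof}
By greedy graph coloring, partition the variables into at most $R$ classes such that no two variables of a class share a term. We make the classes integral one at a time.

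Fix the current class $D$, and hold all other variables at their current values. Every term involves at most one variable of $D$, and its other factors lie in $[0,1]$. Hence
\[
G_r=\text{const}+\sum_{v\in D}\sum_a c_{r,v,a}\,y_{v,a},\qquad\text{where }\sum_r|c_{r,v,a}|\le\lambda\text{ for all }v\text{ and }a .
\]
Call an entry $y_{v,a}$ with $v\in D$ \emph{floating} if it lies in $(0,1)$, and suppose that there are $Z\ge1$ floating entries. Call a row $r$ \emph{large} if the sum of $|c_{r,v,a}|$ over the floating entries exceeds $2\lambda$. There are fewer than $Z/2$ large rows. A variable with a floating entry has at least two, so there are at most $Z/2$ such variables.

Consequently, there is a nonzero direction $\delta$, supported on the floating entries, that preserves all large rows and all sums $\sum_ay_{v,a}$. Let $\alpha,\alpha'>0$ be maximal such that $y+\alpha\delta$ and $y-\alpha'\delta$ are fractional assignments. For (i), move to the first point. For (ii), move to the first point with probability $\alpha'/(\alpha+\alpha')$ and to the second otherwise, which preserves $y$ in expectation. At least one more entry becomes integral, and we repeat until $D$ is integral.

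The coefficients $c_{r,v,a}$ stay fixed during this process, and they depend only on initial or integral values. We may take $\delta$ to be an integer vector of polynomial bit length. Each step multiplies the common denominator of $y$ by the absolute value of one entry of $\delta$, so all numbers keep polynomial size.

A row does not change while it is large, and afterwards it changes by at most $2\lambda$. Summing over the classes gives (i). In case (ii), $G_r$ is affine in the variables of the current class, so its values after each class form a martingale. This martingale has at most $R$ steps, each of size at most $2\lambda$. By Azuma's inequality, it deviates from its initial value by more than $\epsilon$ with probability at most $2\exp(-\epsilon^2/(8\lambda^2R))$. Taking $\epsilon=2\lambda\sqrt{2Ru}$ gives (ii).
\end{proof}

\Barrier*

\begin{proof}
Take $d$ disjoint blocks $B_1,\dots,B_d$ of $d$ items each. For $b\in[d]$, let $f_b(T)=d\,|T\cap B_b|$. This is the coverage function given by $d$ copies of every singleton in $B_b$. Let $f_0$ be the coverage function given by all pairs of items that lie in a common block. Each item belongs to $2d-1$ sets.

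Fix a $2$-coloring, and suppose that $B_b$ contains $d/2+u_b$ items of the first color. If $|u_b|\ge\sqrt d/4$ for some $b$, then $f_b$ deviates from its mean by at least $d^{3/2}/4$, and we are done. Otherwise, consider the number of monochromatic pairs in $B_b$, which is
\[
\binom{d/2+u_b}{2}+\binom{d/2-u_b}{2}=\frac{d^2}{4}-\frac d2+u_b^2 .
\]
Under a uniformly random coloring, its expectation is $d^2/4-d/4$. Every block therefore has at least $3d/16$ fewer monochromatic pairs than expected. A pair is missed by one color class exactly when it is monochromatic in the other color. Summing over the blocks, one of the two classes $T$ satisfies $f_0(T)-\E f_0(X)\ge3d^2/32\ge d^{3/2}/8$.
\end{proof}

\end{document}
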